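\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[leqno]{amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tw}{tw}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcounter{claim}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{claim}\noindent(\theclaim) \emph{#1}\par\medskip}

\title[A grid theorem for induced subgraphs]{Walls, constellations and layered wheels:\\ a grid theorem for induced subgraphs}
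\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Which induced subgraphs must appear in a graph of large treewidth? When the maximum degree is bounded, Korhonen proved that a subdivided wall or its line graph must appear. Without a degree bound there are further constructions, and we give a list that covers all graphs. We prove that every graph of sufficiently large treewidth contains one of the following as an induced subgraph:
\begin{itemize}
\item a large complete graph, a subdivision of a large wall, or the line graph of such a subdivision;
\item a large \emph{constellation}: a stable set and a collection of pairwise anticomplete paths, where every vertex of the stable set has a neighbor in every path; or
\item a \emph{layered wheel} with many layers: a collection of paths running side by side, where a vertex of the first path has a neighbor in each of the others, and the other paths repeat this pattern on both sides of it.
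\end{itemize}
No outcome can be omitted. The definition of a layered wheel leaves some edges between the paths unspecified. Some freedom of this kind is necessary, because the theorem fails if any fixed graph is forbidden in the wheels.
\end{abstract}

\maketitle

\section{Introduction}

Graphs are finite and have no loops or parallel edges. A \emph{tree decomposition} of a graph $G$ is a tree with a subset of $V(G)$, called a \emph{bag}, at each node, such that the nodes whose bags contain a given vertex form a non-empty subtree, and the two ends of every edge share a bag. The \emph{treewidth} $\tw(G)$ is the least $w$ for which $G$ has a tree decomposition with all bags of size at most $w+1$. Let $W_{t\times t}$ be the $t$-by-$t$ \emph{wall}, or hexagonal grid (see \cite{II} for a formal definition). At the level of subgraphs, walls are the only cause of large treewidth.

\begin{theorem}[Robertson and Seymour \cite{RS}]
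For every $t$, every graph of sufficiently large treewidth has a subdivision of $W_{t\times t}$ as a subgraph.
\end{theorem}

We study the corresponding problem for induced subgraphs, and from now on ``$G$ \emph{contains} $H$'' means that $H$ is isomorphic to an induced subgraph of $G$. Abrishami, Chudnovsky, Dibek, Hajebi, Rz\k{a}\.zewski, Spirkl and Vu\v{s}kovi\'c \cite{II} call a family $\cF$ of graphs \emph{useful} if the graphs that contain no member of $\cF$ have bounded treewidth, and they set the goal of characterizing the useful families. The finite ones were determined by Lozin and Razgon \cite{LR}.

Four types of graphs have to appear in any answer. The \emph{$t$-basic obstructions} are $K_{t+1}$, $K_{t,t}$, the subdivisions of $W_{t\times t}$, and the line graphs of these subdivisions. A graph is \emph{$t$-clean} if it contains none of them. Aboulker, Adler, Kim, Sintiari and Trotignon \cite{AAKST} conjectured that nothing else is needed when the degree is bounded. Special cases were established in \cite{II}, and Korhonen proved the conjecture.

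\begin{theorem}[Korhonen \cite{Korhonen}]\label{thm:korhonen}
For all $t,\Delta$ there exists $\kappa(t,\Delta)$ such that every $t$-clean graph of maximum degree at most $\Delta$ has treewidth at most $\kappa(t,\Delta)$.
\end{theorem}

In general, clean graphs can have arbitrarily large treewidth, and the known examples are of two kinds. The first kind includes the graphs of Pohoata \cite{Pohoata} and Davies \cite{Davies}, and those of Bonamy et al.\ \cite{Bonamy}. Two vertex sets are \emph{anticomplete} if they are disjoint and no edge joins them. A \emph{$t$-constellation} is a graph whose vertex set is partitioned into a stable set $X$ of size $t$ and $t$ pairwise anticomplete induced paths, such that every vertex of $X$ has a neighbor in each of the paths. Chudnovsky, Hajebi and Spirkl \cite{XVI} proved that a clean graph with a large complete bipartite induced minor contains a large constellation. They also determined the induced obstructions to bounded pathwidth \cite{XVIII}.

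The second kind consists of the layered wheels of Sintiari and Trotignon \cite{ST} and their later variants \cite{ABBT,CFHSS,CT}. Let us call a graph \emph{$t$-bare} if it is $t$-clean and contains no $t$-constellation. Layered wheels show that bare graphs still have unbounded treewidth. There are upper bounds on the treewidth of such graphs in terms of their number of vertices \cite{IX,XV}. As far as we know, however, there has been no general theorem saying that they must contain anything like a layered wheel. We prove one, and to state it we first need to say what a layered wheel is.

A \emph{track} is a graph together with a partition of its vertex set into induced paths, called \emph{layers}, and a closed interval $\lambda(v)$ of positive length for each vertex $v$, such that the following hold for some interval $[p,q]$, called the \emph{span}.
\begin{itemize}
\item[(T1)] If $v_1,\dots,v_n$ are the vertices of a layer in order, then $\lambda(v_1)$ starts at $p$, each $\lambda(v_{i+1})$ starts where $\lambda(v_i)$ ends, and $\lambda(v_n)$ ends at $q$.
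\item[(T2)] If $u$ and $v$ are adjacent, then $\lambda(u)\cap\lambda(v)\neq\emptyset$.
\end{itemize}
So the layers run side by side, and all edges between them are vertical. A \emph{stretch} is a non-empty open subinterval $J$ of the span. For a layer $L$, let $L[J]$ be the subpath formed by the vertices whose intervals meet $J$. For a set $\cS$ of layers, let $\cS[J]$ be the graph induced on the union of the paths $L[J]$ with $L\in\cS$. After intersecting all intervals with the closure of $J$, the graph $\cS[J]$ is again a track. Here (T2) is preserved because three pairwise intersecting intervals have a common point.

\begin{definition}\label{def:wheel}
Every track with one layer is a \emph{$1$-layered wheel}. For $k\geq2$, a track with layers $L_1,\dots,L_k$, in this order, is a \emph{$k$-layered wheel} if there are a vertex $x\in L_1$ and three disjoint stretches $J^-,J^0,J^+$, from left to right, such that the following hold with $\cS=\{L_2,\dots,L_k\}$.
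\begin{itemize}
\item[(W1)] $\cS[J^-]$, $\cS[J^0]$ and $\cS[J^+]$ are pairwise anticomplete.
\item[(W2)] $x$ has a neighbor in each of $L_2[J^0],\dots,L_k[J^0]$, and has no neighbor in $\cS[J^-]$ or $\cS[J^+]$.
\item[(W3)] $\cS[J^-]$ and $\cS[J^+]$ are $(k-1)$-layered wheels, both with their layers in the order $L_2,\dots,L_k$.
\end{itemize}
\end{definition}

For an example, take $k$ long paths of equal length. Join the middle vertex of $L_1$ to the middle vertices of $L_2,\dots,L_k$, and repeat with $L_2,\dots,L_k$ in each of the two halves. This graph is close to the construction in \cite{CFHSS}. In every $k$-layered wheel, each two layers are joined by an edge, so there is a $K_k$ minor. Also, no point lies in more than $2k$ intervals. Hence the treewidth and the pathwidth are both between $k-1$ and $2k-1$. Here is our main result.

\begin{theorem}\label{thm:main}
For all positive integers $t,k$ there exists $c$ such that every graph of treewidth at least $c$ contains a $t$-basic obstruction, a $t$-constellation, or a $k$-layered wheel.
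\end{theorem}

The treewidth of each of these graphs tends to infinity with its parameter. So we obtain a characterization of the useful families.

\begin{corollary}
A family $\cF$ of graphs is useful if and only if there exists $t$ such that every $t$-basic obstruction, every $t$-constellation and every $t$-layered wheel contains a member of $\cF$.
\end{corollary}

Theorem~\ref{thm:main} is less explicit than the grid theorem in one respect. Definition~\ref{def:wheel} does not list all edges between the layers, and it allows any further edges that respect (T2), (W1) and (W2) at every level of the recursion. In particular, a layered wheel may contain one of the other obstructions, and we do not claim that our wheels satisfy the axioms for layered wheels proposed in \cite{ABBT}. Some freedom of this kind cannot be avoided. We deduce the second part of the next statement from a theorem of Alecu, Bonnet, Bureo Villafana and Trotignon \cite{ABBT}.

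\begin{theorem}\label{thm:sharp}
Theorem~\ref{thm:main} becomes false if we omit the complete graphs, the subdivided walls, their line graphs, the constellations, or the layered wheels. For every graph $H$, it also becomes false if we require the layered wheel not to contain $H$.
\end{theorem}

We now outline the proof of Theorem~\ref{thm:main}. Its main tool is a version of Theorem~\ref{thm:korhonen} in which the degree is unrestricted, and only the number of branch sets seen by a vertex is bounded.

\begin{theorem}\label{thm:hub}
For all positive integers $t,m$ there exists $N=N(t,m)$ with the following property. Let $G$ be $t$-clean, and let $A_1,\dots,A_N,B_1,\dots,B_N$ be pairwise disjoint connected subsets of $V(G)$ such that there is an edge between $A_i$ and $B_j$ for all $i,j$. Then some vertex in one of these sets has neighbors in at least $m$ of the other sets.
\end{theorem}

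Informally, we call such a vertex a \emph{hub}. Theorem~\ref{thm:hub} would follow from the conjecture of Gartland and Lokshtanov on dominated balanced separators (see \cite{CMPR}), but it has a short direct proof. If there is no hub, we shorten the branch sets through the vertices of high degree, letting them overlap a little, until the degree is bounded.

Next we find a track with many pairwise adjacent layers. In a bare track, two mechanisms then feed each other. Many pairwise adjacent layers force many hubs. Conversely, many hubs force the layers to be adjacent between their attachments, since otherwise there is a constellation. So one stretch with many pairwise adjacent layers splits into many such stretches, with hubs in between, and repeating this produces the wheel.

\subsection*{Structure of the paper}
The rest of this section fixes notation and states the results that we quote. Section~\ref{sec:hubs} proves Theorem~\ref{thm:hub} and two consequences. Section~\ref{sec:tracks} finds the track, and Section~\ref{sec:wheels} finds a layered wheel inside it, which proves Theorem~\ref{thm:main}. Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp}.

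\subsection{Definitions and notation}
We identify a vertex set with the subgraph that it induces. Connected sets are non-empty. A \emph{path in $G$} is an induced path, possibly with a single vertex. Two disjoint sets are \emph{adjacent} if some edge joins them. We write $R(a,b)$ for the least $n$ such that every $n$-vertex graph has a clique of size $a$ or a stable set of size $b$. Induced subgraphs of $t$-clean graphs are $t$-clean, and the same holds for $t$-bare graphs.

\subsection{Two results on clean graphs}
Apart from Theorem~\ref{thm:korhonen}, the proof of Theorem~\ref{thm:main} uses Ramsey's theorem, the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST}, and the following two results. The first builds on work of Fomin, Golovach and Thilikos \cite{FGT}.

\begin{theorem}[Aboulker, Adler, Kim, Sintiari and Trotignon \cite{AAKST}]\label{thm:minor}
For all $t,n$, every $t$-clean graph of sufficiently large treewidth has a $K_n$ minor.
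\end{theorem}

\begin{theorem}[K\"uhn and Osthus \cite{KO}]\label{thm:KO}
For every graph $H$ and every $s$, every graph of sufficiently large average degree has $K_{s,s}$ as a subgraph or contains a subdivision of $H$.
\end{theorem}

A graph that has $K_{s,s}$ as a subgraph, where $s=R(t+1,t)$, contains $K_{t+1}$ or $K_{t,t}$. Thus Theorem~\ref{thm:KO} with $H=W_{t\times t}$ bounds the average degree of $t$-clean graphs. By repeatedly removing a vertex of minimum degree and placing it last, we get the following.

\begin{lemma}\label{lem:degenerate}
For every $t$ there exists $d$ such that the vertices of every $t$-clean graph can be ordered so that each vertex has at most $d$ earlier neighbors.
\end{lemma}

\section{Hubs in minor models}\label{sec:hubs}

We begin with Theorem~\ref{thm:hub}. The idea of thinning out a model around one vertex at a time goes back to Korhonen \cite{Korhonen}. Here we treat the vertices in a degeneracy order, and we allow the branch sets to share vertices.

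\begin{proof}[Proof of Theorem~\ref{thm:hub}]
Let $d$ be as in Lemma~\ref{lem:degenerate}, and let $\kappa=\kappa(t,d+3m)$ be as in Theorem~\ref{thm:korhonen}. Choose a connected bipartite graph $F$ of maximum degree three with
\[\tw(F)+1>m(\kappa+1).\]
For instance, take a large wall and subdivide each edge once. We show that $N=|V(F)|$ works.

Suppose not. Since $F$ is bipartite, we can select distinct sets $X_f$, for $f\in V(F)$, among the given sets so that $X_f$ and $X_g$ are adjacent whenever $fg\in E(F)$. We may assume that the sets $X_f$ partition $V(G)$. For $v\in V(G)$, let $\Phi(v)$ be the set of all $f$ such that $X_f$ contains $v$ or a neighbor of $v$. By assumption, $|\Phi(v)|\leq m$. For every $fg\in E(F)$, choose an edge between $X_f$ and $X_g$, and call its ends \emph{terminals}. Every $X_f$ contains at least one and at most three terminals.

Order $V(G)$ as $v_1,\dots,v_n$ so that each vertex has at most $d$ earlier neighbors. Start with $Y_f=X_f$ for all $f$, and call a vertex \emph{alive} while it belongs to at least one set $Y_f$. We modify these sets in $n$ steps. If $v_i$ is not alive at the start of step $i$, we do nothing in that step. Otherwise, we do the following for every $f$ such that $v_i$ has at least four neighbors in $X_f\cap Y_f$. For each terminal of $X_f$, take a shortest path in $Y_f\cup\{v_i\}$ from $v_i$ to that terminal, and replace $Y_f$ by the union of these paths.

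The only vertex that can enter a set in step $i$ is $v_i$, and it does so only if it is already alive. Therefore, by induction on the number of steps:

\sta{\label{st:inv}At all times, $Y_f$ is connected and contains the terminals of $X_f$, and every $v\in Y_f$ satisfies $f\in\Phi(v)$. A vertex that is not alive never becomes alive again. Before step $j$, if $v_j\in Y_f$, then $v_j\in X_f$.}

Let $G'$ be the graph induced on the vertices that are alive at the end.

\sta{\label{st:deg}$G'$ has maximum degree at most $d+3m$.}

Let $v_i\in V(G')$. Then $v_i$ was alive at the start of step $i$. A shortest path starting at $v_i$ contains at most one neighbor of $v_i$. So at the end of step $i$, the vertex $v_i$ has at most three neighbors in $X_f\cap Y_f$ for each $f$, and it has none unless $f\in\Phi(v_i)$. Now let $v_j$ be a neighbor of $v_i$ in $G'$ with $j>i$. It was alive at the end of step $i$, and by \eqref{st:inv} it belonged to $X_f\cap Y_f$ for some $f$ at that time. Thus $v_i$ has at most $3m$ later neighbors in $G'$. It has at most $d$ earlier neighbors. This proves \eqref{st:deg}.

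\medskip
By \eqref{st:deg} and Theorem~\ref{thm:korhonen}, $G'$ has a tree decomposition with bags of size at most $\kappa+1$. Replace each bag by the set of all $f\in V(F)$ for which the final set $Y_f$ meets it. The sets $Y_f$ are connected, and for $fg\in E(F)$ the edge chosen between $X_f$ and $X_g$ has one end in $Y_f$ and the other in $Y_g$. So we obtain a tree decomposition of $F$. By \eqref{st:inv}, every vertex lies in at most $m$ of the sets $Y_f$, so the new bags have size at most $m(\kappa+1)$. This contradicts the choice of $F$, and proves Theorem~\ref{thm:hub}.
\end{proof}

We iterate this theorem in two ways. The first gives many hubs for the same branch sets.

\begin{lemma}\label{lem:manyhubs}
For all $t,m,n$ there exists $N$ with the following property. Let $G$ be $t$-clean, and let $\cX$ be a family of at least $N$ pairwise disjoint and pairwise adjacent connected sets in $G$. Then there are a stable set $X$ of size $m$ and a subfamily $\cX'\subseteq\cX$ of size $n$ such that every vertex of $X$ lies in a member of $\cX\setminus\cX'$ and has a neighbor in every member of $\cX'$.
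\end{lemma}

\begin{proof}
Let $r=R(t+1,m)$. Put $n_r=n$ and $n_{i-1}=2N(t,n_i)$ for $i=r,\dots,1$, and let $N=n_0$. Choose $\cX_0\subseteq\cX$ of size $n_0$. Given $\cX_{i-1}$ of size $n_{i-1}$, split it into two halves and apply Theorem~\ref{thm:hub}. We get $\cX_i\subseteq\cX_{i-1}$ of size $n_i$, and a vertex $x_i$ in a member of $\cX_{i-1}\setminus\cX_i$ that has a neighbor in every member of $\cX_i$. The vertices $x_1,\dots,x_r$ are distinct, and $G$ does not contain $K_{t+1}$, so $m$ of them form a stable set. Take $\cX'=\cX_r$.
\end{proof}

The second says that in a bare graph, two families of anticomplete paths have few adjacent pairs. It also follows from the main theorem of \cite{XVI}, but the proof is now short.

\begin{lemma}\label{lem:sparse}
For every $t$ and every $\varepsilon>0$ there exists $g=g(t,\varepsilon)$ with the following property. Let $G$ be $t$-bare. Let each of $\cA$ and $\cB$ be a family of at least $g$ pairwise anticomplete paths in $G$, where every member of $\cA$ is disjoint from every member of $\cB$. Then at most $\varepsilon|\cA||\cB|$ pairs in $\cA\times\cB$ are adjacent.
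\end{lemma}

\begin{proof}
Put $n_{2t}=t$ and $n_{i-1}=\max\{N(t,n_i),\,n_i+1\}$ for $i=2t,\dots,1$. Suppose that the lemma fails for a sufficiently large $g$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem, there are $\cA_0\subseteq\cA$ and $\cB_0\subseteq\cB$, both of size $n_0$, such that all pairs in $\cA_0\times\cB_0$ are adjacent.

Given $\cA_{i-1}$ and $\cB_{i-1}$ of size $n_{i-1}$, Theorem~\ref{thm:hub} provides a vertex $x_i$ in one of their members that has neighbors in $n_i$ other members. The paths in each family are pairwise anticomplete, so these $n_i$ members all belong to the opposite family. Keep them, and keep $n_i$ members of the family of $x_i$ that do not contain $x_i$. This defines $\cA_i$ and $\cB_i$.

At least $t$ of the vertices $x_1,\dots,x_{2t}$ come from the same family, say $\cA$. They lie in distinct members of $\cA$, so they form a stable set. Each of them has a neighbor in each of the $t$ paths of $\cB_{2t}$. Hence $G$ contains a $t$-constellation, a contradiction.
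\end{proof}

We will often apply Lemma~\ref{lem:sparse} with $\cA$ a stable set, viewed as a family of one-vertex paths.

\section{Tracks with pairwise adjacent layers}\label{sec:tracks}

Tracks arise from minimal linkages. The next lemma is a variant of the standard fact that a unique linkage between two sets can be swept from one end to the other.

\begin{lemma}\label{lem:sweep}
Let $G$ be a graph and let $A,B\subseteq V(G)$. Let $Z\subseteq V(G)$ be minimal such that $Z$ includes $q$ pairwise disjoint connected sets that each meet both $A$ and $B$. Then $Z$ is a track with $q$ layers. Moreover, each layer meets $A$ exactly in its first vertex, and meets $B$ exactly in its last vertex.
\end{lemma}

\begin{proof}
By minimality, $Z$ is partitioned into paths $L_1,\dots,L_q$ with the property in the last sentence of the lemma. It remains to define the intervals.

We keep a \emph{current} vertex $c_i$ on each $L_i$, which is initially its first vertex. The vertices of $L_i$ before $c_i$ are \emph{past}, and those after $c_i$ are \emph{future}. A \emph{move} replaces $c_i$ by its successor on $L_i$, for all $i$ in some non-empty set. We maintain the condition that no past vertex has a future neighbor. It holds at the start.

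\sta{\label{st:move}If there is a future vertex, then some move preserves this condition.}

Form a digraph on the indices $i$ for which $L_i$ has a future vertex. For $i\neq j$, put an arc from $i$ to $j$ if $c_i$ has a future neighbor in $L_j$. Let $S$ be a strongly connected component with no arc leaving it. We claim that if $i\in S$ and $v$ is a future neighbor of $c_i$, then $v$ is the successor of $c_j$ for some $j\in S$.

Let $v\in L_j$. If $j=i$, the claim holds because $L_i$ is induced. Otherwise $j\in S$, and the arc $ij$ lies on a directed cycle. For each arc $ab$ of this cycle, join the part of $L_a$ up to $c_a$ to the part of $L_b$ from a future neighbor of $c_a$ onward. For the arc $ij$, use $v$ as this neighbor. Keep the paths whose indices are not on the cycle. This gives $q$ pairwise disjoint connected sets that each meet $A$ and $B$. By minimality they cover $Z$, so $v$ is the successor of $c_j$, as claimed.

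Hence, if we advance $c_i$ for all $i\in S$, then none of the new past vertices has a future neighbor. This proves \eqref{st:move}.

\medskip
Make such moves at times $1,2,\dots,s$ until no future vertex remains, and take $[0,s+1]$ as the span. Let $\lambda(v)$ be the closed interval of time during which $v$ is current. Then (T1) holds. If $\lambda(u)$ ends strictly before $\lambda(v)$ starts, then at some moment $u$ is past and $v$ is future, so $u$ and $v$ are nonadjacent. Thus (T2) holds.
\end{proof}

We now find a track whose layers are pairwise adjacent. The underlying dichotomy, that many disjoint paths are either pairwise adjacent or lead to a subdivided clique, is familiar from the study of strong blocks \cite{VII,XVIII}.

\begin{theorem}\label{thm:track}
For all $t,N$, every $t$-bare graph of sufficiently large treewidth contains a track with $N$ pairwise adjacent layers.
\end{theorem}

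\begin{proof}
Let $r=\max\{4,|V(W_{t\times t})|\}$ and $\varepsilon=r^{-4}$, and let $g=g(t,\varepsilon)$ be as in Lemma~\ref{lem:sparse}. Put $m=g+r$ and $q=R(N,g)$. Let $G$ be $t$-bare with sufficiently large treewidth, and suppose that $G$ contains no track as in the statement.

By Theorem~\ref{thm:minor} and Lemma~\ref{lem:manyhubs}, there are a stable set $X$ of size $m$ and $q\binom m2$ pairwise disjoint connected sets in $G\setminus X$, such that every vertex of $X$ has a neighbor in each of these sets. Distribute the sets among the pairs of vertices of $X$, giving $q$ sets to each pair.

\sta{\label{st:families}For each pair $\{a,b\}\subseteq X$ there is a family $\cP_{ab}$ of $g$ pairwise anticomplete paths in $G\setminus X$, each of which is the interior of a path from $a$ to $b$. Paths from different families are disjoint.}

Let $U$ be the union of the sets given to $\{a,b\}$. Let $A$ and $B$ be the sets of neighbors of $a$ and of $b$ in $U$. Choose $Z\subseteq U$ minimal as in Lemma~\ref{lem:sweep}. Then $Z$ is a track with $q$ layers, and each layer is the interior of a path from $a$ to $b$. Deleting layers from a track leaves a track, so no $N$ of these layers are pairwise adjacent. By the choice of $q$, some $g$ of them are pairwise anticomplete. This proves \eqref{st:families}.

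\medskip
Choose distinct vertices $x_1,\dots,x_r\in X$ uniformly at random. Then, independently for all $i<j$, choose $P_{ij}\in\cP_{x_ix_j}$ uniformly at random.

Condition on $x_1,\dots,x_r$. By Lemma~\ref{lem:sparse}, any two of the chosen paths are adjacent with probability at most $\varepsilon$. Next let $l\notin\{i,j\}$, and condition only on $x_i$ and $x_j$. Then $x_l$ and $P_{ij}$ are independent and uniform in $X\setminus\{x_i,x_j\}$ and $\cP_{x_ix_j}$. By Lemma~\ref{lem:sparse} again, $x_l$ has a neighbor in $P_{ij}$ with probability at most $\varepsilon$.

There are fewer than $r^4$ events of these two types, so for some choice none of them occurs. The chosen vertices and paths then induce a subdivision of $K_r$ in which every edge is subdivided at least once. Such a graph contains a subdivision of every graph with at most $r$ vertices, and in particular of $W_{t\times t}$. This contradiction proves Theorem~\ref{thm:track}.
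\end{proof}

\section{Layered wheels}\label{sec:wheels}

The following lemma is the step that we repeat. From one collection of pairwise adjacent layers it produces many such collections, on the same layers but in separate stretches, each with a hub of its own.

\begin{lemma}\label{lem:split}
For all $t,m,n$ there exists $N$ with the following property. In every $t$-bare track with at least $N$ pairwise adjacent layers, there are a set $\cS$ of $n$ layers, disjoint stretches $J_1,\dots,J_m$ from left to right, and distinct pairwise nonadjacent vertices $x_1,\dots,x_m$ on layers outside $\cS$, such that:
\begin{enumerate}[\rm(i)]
\item the tracks $\cS[J_1],\dots,\cS[J_m]$ are pairwise anticomplete;
\item for each $j$, the layers of $\cS[J_j]$ are pairwise adjacent; and
\item for each $j$, the vertex $x_j$ has a neighbor in every layer of $\cS[J_j]$.
\end{enumerate}
\end{lemma}

\begin{proof}
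We may assume that $n\geq t+1$. Let $g=g(t,\frac12)$ be as in Lemma~\ref{lem:sparse}, and let $h=18m$. Apply Lemma~\ref{lem:manyhubs} to the pairwise adjacent layers. If $N$ is large enough, we get a stable set $X$ of size $gh$ and a set $\cS_0$ of layers, as large as we wish in terms of $t,m,n$, such that every vertex of $X$ lies outside these layers and has a neighbor in each of them.

For $x\in X$ and $L\in\cS_0$, choose a neighbor $u(x,L)$ of $x$ in $L$. Each layer $L\in\cS_0$ orders $X$, possibly with ties, according to the positions of the vertices $u(x,L)$ along $L$. The number of possible orders depends only on $|X|$. So, after shrinking $\cS_0$, we may assume that all its layers give the same order, with the same ties. Break the ties arbitrarily, and cut $X$ into consecutive blocks $X_1,\dots,X_h$ of size $g$. Let $P_b(L)$ be the minimal subpath of $L$ that contains $u(x,L)$ for all $x\in X_b$. The paths $P_1(L),\dots,P_h(L)$ appear along $L$ in this order, where one path may start at the vertex at which the previous one ends.

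\sta{\label{st:adjacent}There is a set $\cS\subseteq\cS_0$ of $n$ layers such that, for every $b$, the paths $P_b(L)$ with $L\in\cS$ are pairwise adjacent.}

Fix $b$. Every vertex of the stable set $X_b$ has a neighbor in $P_b(L)$ for every $L\in\cS_0$. So by Lemma~\ref{lem:sparse}, no $g$ of these paths are pairwise anticomplete. Applying Ramsey's theorem once for each $b\in\{1,\dots,h\}$ proves \eqref{st:adjacent}.

\medskip
Let $\sigma_b(L)$ be the union of the intervals of the vertices of $P_b(L)$. It is a closed interval by (T1). By \eqref{st:adjacent} and (T2), the intervals $\sigma_b(L)$ with $L\in\cS$ pairwise intersect, so they have a common point $p_b$.

\sta{\label{st:between}For every $L\in\cS$ and $4\leq b\leq h-3$, the interval $\sigma_b(L)$ is contained in the open interval $(p_{b-3},p_{b+3})$.}

First we show that every path $P_a(L)$ has at least two vertices. Suppose that one of them has a single vertex. All layers give the same ties, so $P_a(L')$ has a single vertex for every $L'\in\cS$. By \eqref{st:adjacent}, these vertices form a clique of size $n\geq t+1$, which is impossible.

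In particular, $P_{b+1}(L)$ and $P_{b+2}(L)$ each have an edge, so some vertex of $L$ lies strictly between $P_b(L)$ and $P_{b+3}(L)$. Its interval has positive length. Hence $\sigma_b(L)$ lies strictly to the left of $\sigma_{b+3}(L)$, which contains $p_{b+3}$. The argument for $p_{b-3}$ is symmetric. This proves \eqref{st:between}.

\medskip
For $j\in\{1,\dots,m\}$, put $b_j=18j-9$. Let $J_j=(p_{b_j-3},p_{b_j+3})$, and choose $x_j\in X_{b_j}$. By \eqref{st:between}, these stretches are disjoint and appear from left to right, and $P_{b_j}(L)\subseteq L[J_j]$ for all $L\in\cS$. This gives (ii) and (iii).

To prove (i), let $j<j'$ and $b=b_j$, and let $L\in\cS$. A vertex $v\in L[J_j]$ has a point of its interval to the left of $p_{b+3}$. By \eqref{st:between}, we have $\sigma_{b+6}(L)\subseteq(p_{b+3},p_{b+9})$. So $v$ precedes $P_{b+6}(L)$ on $L$, and $\lambda(v)$ lies strictly to the left of $p_{b+9}$. Similarly, a vertex $v'\in L[J_{j'}]$ has a point of its interval to the right of $p_{b+15}$, while $\sigma_{b+12}(L)\subseteq(p_{b+9},p_{b+15})$. So $\lambda(v')$ lies strictly to the right of $p_{b+9}$. The point $p_{b+9}$ does not depend on $L$. By (T2), it follows that $\cS[J_j]$ and $\cS[J_{j'}]$ are anticomplete. This proves Lemma~\ref{lem:split}.
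\end{proof}

\begin{theorem}\label{thm:wheel}
For all $t,k$ there exists $N_k=N_k(t)$ such that in every $t$-bare track with at least $N_k$ pairwise adjacent layers, some $k$ layers, suitably ordered, form a $k$-layered wheel.
\end{theorem}

\begin{proof}
We use induction on $k$, with $N_1=1$. Let $k\geq2$, and put
\[n=N_{k-1},\qquad g=g\bigl(t,\tfrac1{2k}\bigr),\qquad m=3gn^{k-1}.\]
Let $N_k$ be the number given by Lemma~\ref{lem:split} for $t,m,n$. Given a $t$-bare track with $N_k$ pairwise adjacent layers, let $\cS$, $J_1,\dots,J_m$ and $x_1,\dots,x_m$ be as in that lemma.

Each $\cS[J_j]$ is a $t$-bare track with $n$ pairwise adjacent layers. By induction, some sequence of $k-1$ layers of $\cS$ forms a $(k-1)$-layered wheel when restricted to $J_j$. There are at most $n^{k-1}$ such sequences, so the same sequence $L_2,\dots,L_k$ works for $3g$ values of $j$. Let $I^-$, $I^0$ and $I^+$ be the first, middle and last $g$ of these values.

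Choose $a\in I^-$, $b\in I^0$ and $c\in I^+$ independently and uniformly at random. Fix $i\in\{2,\dots,k\}$. The paths $L_i[J_j]$ with $j\in I^-$ are pairwise anticomplete, and the vertices $x_j$ with $j\in I^0$ form a stable set disjoint from them. By Lemma~\ref{lem:sparse}, the probability that $x_b$ has a neighbor in $L_i[J_a]$ is at most $\frac1{2k}$. The same bound holds for $L_i[J_c]$. Since $2(k-1)\cdot\frac1{2k}<1$, we can choose $a,b,c$ so that $x_b$ has no neighbor in any of these $2(k-1)$ paths.

Let $L_1$ be the layer that contains $x_b$. It does not belong to $\cS$. The track with layers $L_1,\dots,L_k$ satisfies Definition~\ref{def:wheel} with $x=x_b$ and $(J^-,J^0,J^+)=(J_a,J_b,J_c)$. Indeed, (W1) follows from Lemma~\ref{lem:split}(i), (W2) follows from Lemma~\ref{lem:split}(iii) and the choice of $a,b,c$, and (W3) follows from the choice of $L_2,\dots,L_k$.
\end{proof}

We can now prove our main result.

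\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ have sufficiently large treewidth. We may assume that $G$ is $t$-bare. By Theorem~\ref{thm:track}, $G$ contains a track with $N_k(t)$ pairwise adjacent layers. By Theorem~\ref{thm:wheel}, this track contains a $k$-layered wheel.
\end{proof}

Theorem~\ref{thm:wheel} also applies to every stretch of the wheel that we have found. So, in a bare graph, the unspecified edges cannot make many layers pairwise adjacent over any stretch without creating a further wheel there.

\section{Sharpness}\label{sec:sharp}

A \emph{theta} consists of two nonadjacent vertices joined by three paths whose interiors are pairwise anticomplete. We use three known constructions.

\begin{theorem}\label{thm:constructions}\leavevmode
\begin{enumerate}[\rm(i)]
\item {\rm(Bonamy et al.\ \cite{Bonamy})} There are graphs of arbitrarily large treewidth that have no $K_{3,3}$ subgraph and no two anticomplete cycles.
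\item {\rm(Sintiari and Trotignon \cite{ST})} There are graphs of arbitrarily large treewidth that contain no theta and no triangle.
\item {\rm(Alecu, Bonnet, Bureo Villafana and Trotignon \cite{ABBT})} For every graph $H$ there is a class of graphs, closed under induced subgraphs and of unbounded treewidth, in which the graphs that do not contain $H$ have bounded treewidth.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Throughout, $t$ and $k$ are large. The graph $K_{t,t}$ is itself a $t$-constellation, so we treat it as one. For each of the five outcomes, we give graphs of unbounded treewidth that contain none of the other four.

Complete graphs contain no other outcome, because the other outcomes have nonadjacent vertices. Subdivided walls and their line graphs have maximum degree at most four, so they contain no $K_{t+1}$, no $t$-constellation and no $k$-layered wheel. Moreover, subdivided walls contain no triangle and their line graphs contain no $K_{1,3}$, so neither type contains the other.

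Large subdivided walls and their line graphs have two anticomplete cycles. So do $k$-layered wheels for $k\geq4$, by (W1) and (W3), since a $3$-layered wheel has a $K_3$ minor. Also, $K_6$ has $K_{3,3}$ as a subgraph. Hence the graphs in Theorem~\ref{thm:constructions}(i) show that constellations are needed.

Every large basic obstruction contains a theta or a triangle. In a $t$-constellation, two vertices of the stable set and three of the paths give a theta. Hence the graphs in Theorem~\ref{thm:constructions}(ii) show that layered wheels are needed.

Finally, let $H$ be a graph, and let $H'$ be the disjoint union of $H$, $K_4$ and $K_1$. Let $\mathcal C$ be the class given by Theorem~\ref{thm:constructions}(iii) for $H'$. If $t$ and $k$ are large enough, then every $t$-basic obstruction, $t$-constellation or $k$-layered wheel in $\mathcal C$ has so large a treewidth that it contains $H'$. But a basic obstruction or a constellation is either complete or has no clique of size four, so it does not contain $H'$. Thus the graphs in $\mathcal C$ are $t$-bare, and every $k$-layered wheel that they contain has a copy of $H$. Since $\mathcal C$ has unbounded treewidth, this proves Theorem~\ref{thm:sharp}.
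\end{proof}

In the last argument, $t$ depends on $H$. This leaves room for a more explicit description of the layered wheels that are unavoidable in $t$-bare graphs when $t$ is fixed, and we have not obtained one. A first step would be to answer the following.

\begin{question}
Does Theorem~\ref{thm:main} remain true if {\rm(W2)} is strengthened to require that the whole layer $L_1$,, and not only the vertex $x$, is anticomplete to $\cS[J^-]$ and $\cS[J^+]$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AAKST} P.~Aboulker, I.~Adler, E.~J.~Kim, N.~L.~D.~Sintiari and N.~Trotignon. On the tree-width of even-hole-free graphs. \emph{European J. Combin.} 98 (2021), 103394.

\bibitem{VII} T.~Abrishami, B.~Alecu, M.~Chudnovsky, S.~Hajebi and S.~Spirkl. Induced subgraphs and tree decompositions VII. Basic obstructions in $H$-free graphs. \emph{J. Combin. Theory Ser. B} 164 (2024).

\bibitem{II} T.~Abrishami, M.~Chudnovsky, C.~Dibek, S.~Hajebi, P.~Rz\k{a}\.zewski, S.~Spirkl and K.~Vu\v{s}kovi\'c. Induced subgraphs and tree decompositions II. Toward walls and their line graphs in graphs of bounded degree. \emph{J. Combin. Theory Ser. B} 164 (2024), 371--403.

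\bibitem{ABBT} B.~Alecu, \'E.~Bonnet, P.~Bureo Villafana and N.~Trotignon. Every graph is essential to large treewidth. Preprint, 2025.

\bibitem{Bonamy} M.~Bonamy, \'E.~Bonnet, H.~D\'epr\'es, L.~Esperet, C.~Geniet, C.~Hilaire, S.~Thomass\'e and A.~Wesolek. Sparse graphs with bounded induced cycle packing number have logarithmic treewidth. \emph{J. Combin. Theory Ser. B} 167 (2024).

\bibitem{IX} M.~Chudnovsky, J.~Codsi, Ajaykrishnan E~S and D.~Lokshtanov. Tree independence IX. A trichotomy for excluded induced minors. arXiv:2607.12090, 2026.

\bibitem{CFHSS} M.~Chudnovsky, D.~Fischer, S.~Hajebi, S.~Spirkl and W.~Suchan. A simple layered-wheel-like construction. Preprint, 2025.

\bibitem{XV} M.~Chudnovsky, P.~Gartland, S.~Hajebi, D.~Lokshtanov and S.~Spirkl. Induced subgraphs and tree decompositions XV. Even-hole-free graphs with bounded clique number have logarithmic treewidth. arXiv:2402.14211, 2024.

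\bibitem{XVI} M.~Chudnovsky, S.~Hajebi and S.~Spirkl. Induced subgraphs and tree decompositions XVI. Complete bipartite induced minors. Preprint, 2024.

\bibitem{XVIII} M.~Chudnovsky, S.~Hajebi and S.~Spirkl. Induced subgraphs and tree decompositions XVIII. Obstructions to bounded pathwidth. Preprint, 2024.

\bibitem{CT} M.~Chudnovsky and N.~Trotignon. On treewidth and maximum cliques. Preprint, 2024.

\bibitem{CMPR} J.~Czy\.zewska, T.~Masa\v{r}\'ik, M.~Pilipczuk and P.~Rz\k{a}\.zewski. What remains of the planar induced minor conjectures? arXiv:2611.09627, 2026.

\bibitem{Davies} J.~Davies. Construction described in an Oberwolfach report (Graph Theory workshop), 2022.

\bibitem{FGT} F.~V.~Fomin, P.~Golovach and D.~M.~Thilikos. Contraction obstructions for treewidth. \emph{J. Combin. Theory Ser. B} 101 (2011), 302--314.

\bibitem{Korhonen} T.~Korhonen. Grid induced minor theorem for graphs of small degree. \emph{J. Combin. Theory Ser. B} 160 (2023), 206--214.

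\bibitem{KST} T.~K\H{o}v\'ari, V.~T.~S\'os and P.~Tur\'an. On a problem of K.~Zarankiewicz. \emph{Colloq. Math.} 3 (1954), 50--57.

\bibitem{KO} D.~K\"uhn and D.~Osthus. Induced subdivisions in $K_{s,s}$-free graphs of large average degree. \emph{Combinatorica} 24 (2004), 287--304.

\bibitem{LR} V.~Lozin and I.~Razgon. Tree-width dichotomy. \emph{European J. Combin.} 103 (2022), 103517.

\bibitem{Pohoata} A.~C.~Pohoata. Unavoidable induced subgraphs of large graphs. Senior thesis, Princeton University, 2014.

\bibitem{RS} N.~Robertson and P.~D.~Seymour. Graph minors. V. Excluding a planar graph. \emph{J. Combin. Theory Ser. B} 41 (1986), 92--114.

\bibitem{ST} N.~L.~D.~Sintiari and N.~Trotignon. (Theta, triangle)-free and (even hole, $K_4$)-free graphs. Part 1: Layered wheels. \emph{J. Graph Theory} 97 (2021), 475--509.

\end{thebibliography}

\end{document}
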